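\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\IIC}{\mathrm{IIC}}
\newcommand{\capa}{\mathrm{cap}}

\begin{document}

\title[Universality of the incipient infinite cluster]{Universality of the incipient infinite cluster for Gaussian free fields and loop soups on metric graphs}
\author{Claude}
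\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the critical Gaussian free field level-set, or equivalently the critical loop soup, on the metric graph of $\Z^d$. For every $d\ge3$, we prove that one and the same incipient infinite cluster (IIC) arises, in local total variation, when the cluster of the origin is conditioned on any of the following:
\begin{enumerate}
\item an arbitrary increasing, translation-invariant property whose probability tends to $0$;
\item intersecting an arbitrary set whose distance to the origin tends to infinity;
\item an arbitrary translation-invariant property that forces volume at least $n$ and has probability $\exp(-o(n^{1-2/d}))$, with $n\to\infty$.
\end{enumerate}
The first two limits hold at a polynomial rate, and the first also holds on every transient vertex-transitive graph. The threshold in the third is optimal.

In particular, the equivalence theorem of Cai and Ding (2024) extends to $d=6$. In all dimensions it also extends to the two constructions that they left open, by volume and by susceptibility, and to conditioning on the exact volume. The proof uses neither quasi-multiplicativity nor sharp one-arm estimates.
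\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the local structure of large critical clusters of the Gaussian free field (GFF) on a metric graph. We begin with the model. Let $d\ge3$, and let $\widetilde\Z^d$ be obtained from $\Z^d$ by turning each edge into an interval of length $d$. The GFF $\phi$ is a continuous centered Gaussian field on $\widetilde\Z^d$. At lattice points, its covariance is the Green's function $G$ of simple random walk. Given the values at these points, it consists of independent Brownian bridges of variance $2$ per unit length.

A \emph{cluster} is a connected component of $\{\phi\ne0\}$. We write $\cC_x$ for the cluster of $x$, and $|K|$ for the \emph{volume} of a set $K$, that is, its number of lattice points. Let $\cC^{>h}$ be the component of $\{\phi>h\}$ containing $0$, which is empty if $\phi_0\le h$. Lupu \cite{Lupu} proved that $\frac12\phi^2$ is the occupation field of the loop soup of intensity $\frac12$, and that the clusters of $\phi$ are the loop clusters. Statements about $|\phi|$ are therefore also statements about the loop soup. He also proved that the level $0$ is critical: $\cC^{>h}$ is a.s.\ bounded for $h\ge0$, and is unbounded with positive probability for $h<0$.

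The critical clusters are by now well understood on large scales. The law of their capacity is explicit \cite{DPR23}. The order of the one-arm probability was found for $d\ne6$ in \cite{CDhigh,CDone} (see also \cite{DPRone}), and very recently for $d=6$ by Gao \cite{Gao} (see also \cite{RSZ}). For $3\le d\le5$, Cai and Ding \cite{CDscale} have constructed the scaling limit.

\subsection{Incipient infinite cluster}

The incipient infinite cluster (IIC), introduced by Kesten \cite{Kesten}, describes a large critical cluster on the scale of the lattice. There are many ways to force a cluster to be large, and one expects them all to give the same limit. Let $B(N):=[-N,N]^d\cap\Z^d$, and let $\partial B(N)$ be its inner boundary. The following are seven standard choices, which we call Types (1)--(7).
\begin{enumerate}
\item Condition on $\cC^{>0}\cap\partial B(N)\ne\emptyset$, and let $N\to\infty$.
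\item Condition on $\cC^{>h}$ being unbounded, and let $h\uparrow0$.
\item Condition on $x\in\cC^{>0}$, and let $x\to\infty$ in $\Z^d$.
\item Condition on $\capa(\cC^{>0})\ge T$, and let $T\to\infty$.
\item Condition on $|\cC^{>0}|\ge n$, and let $n\to\infty$.
\item Condition on $|\cC^{>0}|=n$, and let $n\to\infty$.
\item Weight $\P$ by $|\cC^{>h}|/\E|\cC^{>h}|$, and let $h\downarrow0$ (the susceptibility measure).
\end{enumerate}
Cai and Ding \cite[Theorem 1.1]{CD} proved that Types (1)--(4) exist and coincide for $d\ne6$. They used quasi-multiplicativity and the framework of \cite{BS}, and they pointed out that their method does not reach $d=6$, the volume, or the susceptibility. Werner \cite[Theorem 3]{Werner} then constructed Type (3) for all $d\ge3$ by means of his switching identity, and described the limit explicitly. His paper also treats other versions of the IIC, and we claim no novelty for Types (2)--(4). To our knowledge, Type (1) for $d=6$ and Types (5)--(7) in every dimension have remained open.

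We use Werner's description in the following form. Let $\psi$ be a GFF. Let $\ell$ be the total local time field of an independent Brownian motion $W$ on $\widetilde\Z^d$ started from $0$, normalized by $\E\ell_v=G(0,v)$. Put
\begin{equation}\label{eq:xi}
\xi:=(\psi^2+2\ell)^{1/2},\qquad \kappa:=\E[1/\xi_0].
\end{equation}
Under $\P_\IIC$, the field $|\phi|$ has the law of $\xi$ weighted by $(\kappa\xi_0)^{-1}$, the cluster of $0$ is positive, and the other clusters have independent uniform signs.

Let $\tB(r)$ be the union of the edges with both endpoints in $B(r)$. For two laws of a field, $\|\mathbb Q-\mathbb Q'\|_r$ denotes the total variation distance between their restrictions to $\tB(r)$. We speak of \emph{local convergence} if this distance tends to $0$ for every $r$.

\begin{theorem}\label{thm:main}
For every $d\ge3$, the measures of Types (1)--(7) converge locally to $\P_\IIC$. (For Types (2) and (7), this refers to the law of $\phi-h$.) Under $\P_\IIC$, the cluster of $0$ is a.s.\ infinite and one-ended.
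\end{theorem}

This implies the convergence on cylinder events considered in \cite{CD}. Theorem \ref{thm:main} follows from results that allow far more general conditionings. A \emph{property} $\cA$ is a Borel set of non-negative, compactly supported continuous functions on $\widetilde\Z^d$. For a cluster $K$, we write $K\in\cA$ if $|\phi|\one_K\in\cA$. We call $\cA$ \emph{increasing} if $f\in\cA$ and $g\ge f$ imply $g\in\cA$, and \emph{invariant} if it is preserved by lattice translations. We set
\[
\nu(\cA):=\P(\cC_0\in\cA),\qquad \widehat\P_\cA:=\P(\,\cdot\mid\phi_0>0,\ \cC_0\in\cA),
\]
and always assume $\nu(\cA)>0$.

\begin{theorem}\label{thm:mono}
For every $d\ge3$, there exist $C,c>0$ such that the following hold for all $r\ge1$.
\begin{enumerate}
\item[(i)] For every increasing invariant property $\cA$,
\[
\|\widehat\P_\cA-\P_\IIC\|_r\le Cr^d\,\nu(\cA)^c.
\]
\item[(ii)] For every $N\ge1$ and every non-empty $A\subset\Z^d\setminus B(N)$,
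\[
\big\|\P(\,\cdot\mid\cC^{>0}\cap A\ne\emptyset)-\P_\IIC\big\|_r\le Cr^dN^{-c}.
\]
\end{enumerate}
\end{theorem}

Item (i) assumes nothing about how $\nu(\cA)$ decays. Besides volume and capacity, it covers large diameter, large $\max_K|\phi|$, large $\int_K\phi^2$, and containing a translate of a given large set. Invariance cannot be dropped, as one sees by conditioning on $\{|\cC_0|\ge n,\phi_0\ge1\}$. The Euclidean structure, however, can be.

\begin{theorem}\label{thm:trans}
Consider a connected, locally finite, transient graph on which a group of automorphisms acts transitively, and define $\P_\IIC$ on its metric graph by \eqref{eq:xi}. If the properties $\cA_j$ are increasing and invariant under the group, and $\nu(\cA_j)\to0$, then $\widehat\P_{\cA_j}$ converges locally to $\P_\IIC$.
\end{theorem}

\subsection{Local statistics of large clusters}

Types (6) and (7) are not increasing. We handle them by showing that, with overwhelming probability, a single large cluster looks like the IIC from a typical one of its points. An \emph{$r$-observable} is a $[0,1]$-valued measurable function $F$ of the restriction of $|\phi|$ to $\tB(r)$. Let $F_x$ be its translate by $x$, and let
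\[
\overline F(K):=|K|^{-1}\sum\nolimits_{x\in K\cap\Z^d}F_x .
\]

\begin{theorem}\label{thm:equi}
For every $d\ge3$, $r\ge1$ and $\epsilon>0$, there exist $c(r,\epsilon)>0$ and $n_0(r,\epsilon)$ such that for all $r$-observables $F$ and all $n\ge n_0$,
\begin{equation}\label{eq:equi}
\P\big(|\cC_0|\ge n,\ |\overline F(\cC_0)-\E_\IIC F|>\epsilon\big)\le\exp\big(-c(r,\epsilon)\,n^{1-2/d}\big).
\end{equation}
The exponent is optimal: for some $F$ and $\epsilon$, the left-hand side is at least $\exp(-Cn^{1-2/d})$ for all large $n$.
\end{theorem}

\begin{corollary}\label{cor:nonmono}
Let $\cA_j$ be invariant properties, not necessarily increasing, such that $K\in\cA_j$ implies $|K|\ge n_j$, where $n_j\to\infty$. If $\log(1/\nu(\cA_j))=o(n_j^{1-2/d})$, then $\widehat\P_{\cA_j}$ converges locally to $\P_\IIC$. The statement is false with $O(\cdot)$ in place of $o(\cdot)$.
\end{corollary}

\begin{remark}
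We do not determine the optimal exponents in Theorem \ref{thm:mono}, and we obtain no rate of convergence for Types (6) and (7).
\end{remark}

\textbf{Related results.} For Bernoulli percolation in high dimensions, conditioning on the exact volume was studied in \cite{HS}, the susceptibility measure in \cite{HJ}, and conditioning on connection to an arbitrary distant set in \cite{CCHS}. In the plane, J\'arai \cite{Jarai} obtained the IIC as the view from a random point of a large cluster. We are not aware of an analogue of Theorem \ref{thm:mono}(i) for any critical percolation model on $\Z^d$.

Several of our tools are borrowed. Detecting connections through the independent signs of clusters goes back to \cite{Lupu}, and weighting a connection event by $|\phi_0|$ was used in \cite{CDone}. We also use Pisier's Gaussian inequality \cite{Pisier}, the Herbst argument for concentration, a counting argument of the kind used for greedy lattice animals \cite{CGGK}, and the classical concatenation of lattice animals.

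\textbf{Constants.} The letters $C$ and $c$ denote positive constants that may change from line to line. They depend only on $d$, unless other parameters are shown in parentheses.

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects the known inputs and the basic properties of $\P_\IIC$. Theorems \ref{thm:mono} and \ref{thm:trans} are proved in Section \ref{sec:mono}, and Theorem \ref{thm:equi} and Corollary \ref{cor:nonmono} in Section \ref{sec:equi}. Section \ref{sec:final} completes the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Properties of the GFF}

We write $G$ also for the covariance of $\phi$ on $\widetilde\Z^d$. Recall that $G(x,y)\asymp(1+|x-y|)^{2-d}$.

\textbf{Harmonic averages.} Let $U(R):=\tB(R)\setminus\partial B(R)$, and let $\cF_R$ be the $\sigma$-field generated by $\phi$ off $U(R)$. Let $\mathbf p(x,y)$ be the probability that simple random walk from $x$ first hits $\partial B(R)$ at $y$. For $x\in B(R/2)$, we have
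\begin{equation}\label{eq:H}
H_x:=\E[\phi_x\mid\cF_R]=\sum_y\mathbf p(x,y)\phi_y,\qquad
\mathrm{Var}(H_x)=\sum_y\mathbf p(x,y)G(y,x)\le \frac CR .
\end{equation}
If $u\ge0$ is harmonic in $B(R-1)$ and $r\le R/2$, then by Harnack's inequality and the difference estimate \cite[Section 6.3]{LL},
\begin{equation}\label{eq:harnack}
|u(x)-u(0)|\le C(r/R)\,u(0),\qquad x\in B(r).
\end{equation}

\textbf{Shifts.} Let $\cE(u,u):=\frac12\int|u'|^2$ be the Dirichlet form, and let $u$ have compact support. By the Cameron--Martin formula, the laws of $\phi$ and $\phi+u$ are within $\cE(u,u)^{1/2}$ in total variation, and
\begin{equation}\label{eq:CM}
\P(\phi+u\in\mathsf A)^2\le e^{\cE(u,u)}\,\P(\phi\in\mathsf A).
\end{equation}
The same holds for a GFF with zero boundary values, if $u$ vanishes on the boundary.

Let $\chi_R$ equal $1$ on $B(R)$ and $0$ at all other lattice points, and be linear on edges. The variable
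\[
T_R:=\cE(\phi,\chi_R)=\tfrac1{2d}\sum\nolimits_{x\in B(R),\,y\notin B(R),\,x\sim y}(\phi_x-\phi_y)
\]
satisfies $\E[T_R\phi_v]=\chi_R(v)$ for all $v$, and $\mathrm{Var}(T_R)\le|B(R)|$. Let $M_r:=\sum_xe_r(x)\phi_x$, where $e_r$ is the equilibrium measure of $B(r)$. Then $\E[M_r\phi_v]=1$ for all $v\in\tB(r)$.

Finally, let $X$ be centered Gaussian, and let $0\le Y\le1$ have mean $m$. Splitting at $X^2=4\,\mathrm{Var}(X)\log(e/m)$ gives
\begin{equation}\label{eq:gauss}
\E[YX^2]\le C\,\mathrm{Var}(X)\,m\log(e/m).
\end{equation}

\subsection{Loop soup and isomorphism theorems}

We write $\sigma_K$ for the sign of $\phi$ on a cluster $K$, and $\sigma_x$ for the sign of $\phi_x$. Besides the FKG inequality, we use the following facts.

\begin{enumerate}
\item[(F1)] All clusters are a.s.\ bounded. Given $|\phi|$, their signs are independent and uniform \cite{Lupu}.

\item[(F2)] Given the clusters of finitely many lattice points and the field on them, the field off the closure $D$ of their union is a GFF with zero boundary values on $D$ \cite[Theorem 8]{DW}. For such a GFF, $\frac12\phi^2$ is the occupation field of the loops that avoid $D$, and its clusters are the clusters of these loops \cite[Proposition 2.1]{Lupu}. In particular, its absolute value is stochastically dominated by $|\phi|$ under $\P$.

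\item[(F3)] We have $\P(x\in\cC_0)\asymp(1+|x|)^{2-d}$ by \cite[Proposition 5.2]{Lupu}, and $\P(\capa(\cC_0)\ge T)\asymp T^{-1/2}$ for $T\ge1$ by \cite{DPR23}.

\item[(F4)] Let $h>0$, and let $\mathcal I$ be random interlacements of intensity $h^2/2$, so that $\mathcal I$ avoids $D$ with probability $e^{-h^2\capa(D)/2}$. One can realize $\frac12(\phi+h)^2$ as the sum of the occupation fields of $\mathcal I$ and of an independent loop soup. The set $\{\phi+h\ne0\}$ then has one unbounded component, which is positive and contains all edges traversed by $\mathcal I$. Its bounded components are the loop clusters that avoid $\mathcal I$, and they have conditionally independent uniform signs. See \cite[Section 6]{Lupu} and \cite[Theorem 2.4]{Szn}.
\end{enumerate}
Since $c|\cC_0|^{1-2/d}\le\capa(\cC_0)\le C|\cC_0|$, (F3) gives
\begin{equation}\label{eq:vol}
cn^{-1/2}\le\P(|\cC_0|\ge n)\le Cn^{-1/6}.
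\end{equation}
These crude bounds take the place of one-arm estimates. Applying (F4) to $-\phi$ gives, for $h\ge0$ and $n\ge1$,
\begin{equation}\label{eq:levelh}
\P(|\cC^{>h}|=n)=\tfrac12\,\E\big[e^{-h^2\capa(\cC_0)/2};\,|\cC_0|=n\big].
\end{equation}
We also use the mass transport principle. Let $g$ be a translation-invariant function of a cluster and the field, and let $Y_x$ be the translates of a random variable $Y_0$. Then, whenever the expectations make sense,
\begin{equation}\label{eq:MT}
\E[g(\cC_0)Y_0]=\E\Big[g(\cC_0)\,|\cC_0|^{-1}\sum\nolimits_{x\in\cC_0\cap\Z^d}Y_x\Big].
\end{equation}

\subsection{The limiting measure}

The first lemma is a form of Dynkin's isomorphism.

\begin{lemma}\label{lem:dynkin}
If $F$ is a bounded function of $|\phi|$ on $\tB(r)$, then $\E[\sigma_0M_rF]=\kappa\,\E_\IIC F$.
\end{lemma}

\begin{proof}
We claim that $\E[\phi_0M_rF(|\phi|)]=\E[F(\xi)]$. Both sides are finite signed measures, so it suffices to take $F=\exp(-\frac12\sum_ik_i\phi_{v_i}^2)$ with $k_i>0$ and $v_i\in\tB(r)$. By Gaussian integration by parts, $u(v):=\E[\phi_vM_rF]/\E F$ satisfies
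\[
u(v)=1-\sum\nolimits_iG(v,v_i)k_iu(v_i),\qquad v\in\tB(r).
\]
By Kac's formula, the expectation of $\exp(-\sum_ik_i\ell_{v_i})$ for Brownian motion started from $v$ satisfies the same equation. The solution is unique, since $G$ is positive definite. Taking $v=0$ proves the claim. Now apply the claim to $F/(|\phi_0|\vee\epsilon)$ and let $\epsilon\downarrow0$.
\end{proof}

The next lemma reduces all our convergence statements to statements about $|\phi|$. We use that, by the Ray--Knight theorem, the set of points at which $W$ accumulates local time during an interval of time is connected.

\begin{lemma}\label{lem:sign}
Let $\mathbb Q$ be the law of a continuous field such that, given its absolute value, the cluster of $0$ is positive and the other bounded clusters have independent uniform signs. Then for all $r,\rho\ge1$,
\[
\|\mathbb Q-\P_\IIC\|_r\le\sup\nolimits_F|\mathbb Q[F]-\E_\IIC F|+Cr^d\rho^{-1/24},
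\]
where the supremum is over $\rho$-observables.
\end{lemma}

\begin{proof}
We may assume that $s:=\lfloor\sqrt\rho\rfloor\ge2r$. Let $\mathsf U$ be the event that every component of $\{|\phi|>0\}\cap\tB(\rho)$ that meets both $\tB(r)$ and $\partial B(\rho)$ contains $0$. On $\mathsf U$, the conditional law of the signs in $\tB(r)$ is determined by $|\phi|$ on $\tB(\rho)$, and it is the same under both measures. It therefore suffices to bound $\P_\IIC(\mathsf U^c)$.

Suppose that no cluster of $\psi$ meets both $\tB(r)$ and $\partial B(s)$, and that $W$ does not return to $\tB(s)$ after hitting $\partial B(\rho)$. By \eqref{eq:vol}, this fails with probability at most $Cr^ds^{-1/6}+Cs/\rho$. Any path in $\{\xi>0\}\cap\tB(s)$ from $\tB(r)$ to $\partial B(s)$ then contains a zero of $\psi$. At that point $W$ has accumulated local time before hitting $\partial B(\rho)$, so the path is connected to $0$ in $\{\xi>0\}\cap\tB(\rho)$. Hence $\mathsf U$ holds for $\xi$. Since $\xi_0^2/G(0,0)$ is chi-squared with three degrees of freedom, $\E[\xi_0^{-2}]<\infty$. The Cauchy--Schwarz inequality completes the proof.
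\end{proof}

\section{Increasing conditionings}\label{sec:mono}

A \emph{weight} is a measurable function $w(K)\in[0,1]$ of a cluster $K$ and of $|\phi|$. It is \emph{invariant} if it is unchanged when $K$ and the field are translated together. Given $w$ and $R\ge1$, we define
\begin{equation}\label{eq:Psi}
\Psi:=\sum\nolimits_{K:\,K\cap B(2R)\ne\emptyset}\sigma_Kw(K),\qquad m:=\E[w(\cC_0)].
\end{equation}
By (F1), for every $x\in B(2R)$ and every integrable function $Y$ of $|\phi|$,
\begin{equation}\label{eq:detect}
\E[\Psi\sigma_xY]=\E[w(\cC_x)Y].
\end{equation}
In particular, $f(x):=\E[w(\cC_x)|\phi_x|]$ equals $\E[\Psi\phi_x]$. We set $\bar f(x):=\sum_y\mathbf p(x,y)f(y)$, so that $\bar f(x)=\E[\Psi H_x]$. For $R\ge2r$, we introduce two error terms:
\begin{align*}
\mathbf I&:=\E\big|\Psi-\E[\Psi\mid\cF_R]\big|,\\
\mathbf S&:=\max_{x,z\in B(r)}\sum\nolimits_y\mathbf p(x,y)\,\E\big[w(\cC_y)\,|\phi_y|\,(|H_z|+R^{-1/2})\big].
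\end{align*}
The first measures the influence on $\Psi$ of the field inside the box. The second measures the harmonic average under the weighted law. The following two propositions are the core of the paper.

\begin{proposition}\label{prop:response}
For every weight $w$, every $R\ge2r$ and every $r$-observable $F$,
\[
\big|\E[(F-\E_\IIC F)\,w(\cC_0)]\big|\le\mathbf I+C|B(r)|^2\,\mathbf S .
\]
\end{proposition}

\begin{proposition}\label{prop:influence}
Let $w$ be invariant. Let $\widehat\Psi$ be a bounded function of $\phi$ that does not decrease when a non-negative continuous function supported in $\tB(R+1)$ is added to $\phi$. Then
\[
\mathbf I\le C\,\E\big[|\Psi-\widehat\Psi|\,(1+|T_R|)\big].
\]
\end{proposition}

Here it is enough to define $\widehat\Psi$ on fields whose clusters are all bounded, since this set is stable under compactly supported perturbations.

The idea is as follows. Raising the field locally changes $\Psi$ in two ways: a cluster may gain or lose the property, or two clusters that both have it may merge or split. These two effects have opposite signs. Their net rate is a discrete Laplacian of $f$, which vanishes for invariant $w$. The second effect needs two rare clusters, so both effects are of order $\nu(\cA)^2$. Thus the conditioning acts on a large box only through its boundary values, and there it acts as an infinitesimal constant shift. By Lemma \ref{lem:dynkin}, such a shift produces $\P_\IIC$.

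\subsection{Proof of Theorem \ref{thm:mono} assuming Propositions \ref{prop:response} and \ref{prop:influence}}\label{sec:monoproof}

Let $\cA$ be increasing, and take $w(K)=\one_{K\in\cA}$, so that $m=\nu(\cA)$. Let $\mathsf E^+$ (resp.\ $\mathsf E^-$) be the event that some positive (resp.\ negative) cluster in $\cA$ meets $B(2R)$. The event $\mathsf E^+$ is increasing in $\phi$ and $\mathsf E^-$ is decreasing. Hence
\[
\widehat\Psi:=\one_{\mathsf E^+}-\one_{\mathsf E^-}
\]
is non-decreasing. If $\mathcal N$ is the number of clusters in $\cA$ that meet $B(2R)$, then $|\Psi-\widehat\Psi|\le\mathcal N\one_{\mathcal N\ge2}$. By (F2), the conditional probability of $\{\cC_y\ne\cC_x,\ \cC_y\in\cA\}$, given $\cC_x$ and the field on it, is at most $\P(\cC_y\in\cA)$. Therefore
\begin{equation}\label{eq:two}
\E|\Psi-\widehat\Psi|\le\Big(\sum\nolimits_{x\in B(2R)}\P(\cC_x\in\cA)\Big)^2 .
\end{equation}

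\textbf{Item (i).} We may assume that $m$ is small. Let $R$ be the largest integer with $b:=|B(2R)|\le m^{-1/6}$, so that $b\ge cm^{-1/6}$. We have $|\Psi-\widehat\Psi|\le b$ and $\mathrm{Var}(T_R)\le b$. Splitting at $|T_R|=b$ in Proposition \ref{prop:influence}, and using \eqref{eq:two}, we get
\begin{equation}\label{eq:Ibound}
\mathbf I\le Cb^3m^2+Ce^{-b/4}\le Cm^{3/2}.
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{eq:H} and \eqref{eq:gauss},
\begin{equation}\label{eq:Sbound}
\mathbf S\le CR^{-1/2}\,m\log(e/m).
\end{equation}
Since $R\asymp m^{-1/(6d)}$, Proposition \ref{prop:response} yields, with $\epsilon=m^c$,
\begin{equation}\label{eq:abs}
|\widehat\P_\cA[F]-\E_\IIC F|\le C\rho^{2d}\epsilon\quad\text{for all $\rho\ge1$ and all $\rho$-observables $F$}.
\end{equation}
(The bound is trivial for $\rho>R/2$.) Lemma \ref{lem:sign} with $\rho=\lceil\epsilon^{-1/(4d)}\rceil$ now proves (i).

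\textbf{Item (ii).} Let $\cA$ be the property of meeting $A$. We may assume that $N$ is large and that $A$ meets $B(N+1)$. Then $m\ge cN^{2-d}$ by (F3). Take $R=\lfloor N^{1/(36d)}\rfloor$.

For $x\in B(2R)$, the probability $\P(\cC_x\in\cA)$ is at most $CN^{-1/6}$ by \eqref{eq:vol}. It is also at most $CR^{d-2}m$, by (F3) and the FKG inequality for positive connections. The events $\mathsf E^\pm$ are now $\cF_R$-measurable, so \eqref{eq:two} gives
\[
\mathbf I\le2\,\E|\Psi-\widehat\Psi|\le CR^{3d}N^{-1/6}m\le Cm/R .
\]
Next, $\bar f(0)=\E[\E[\Psi\mid\cF_R]\,\phi_0]$ and $f(0)=\E[\Psi\phi_0]$. Splitting at $|\phi_0|=R^{1/8}$, we obtain
\[
\bar f(0)\le f(0)+\E\big[|\Psi-\E[\Psi\mid\cF_R]|\,|\phi_0|\big]
\le R^{1/8}(m+\mathbf I)+CR^de^{-cR^{1/4}}\le CR^{1/8}m .
\]
Splitting at $|H_z|=R^{-1/4}$, and using \eqref{eq:H} and \eqref{eq:harnack}, we then get
\[
\mathbf S\le CR^{-1/4}\bar f(0)+Ce^{-c\sqrt R}\le CR^{-1/8}m .
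\]
Thus \eqref{eq:abs} holds with $\epsilon=N^{-c}$, and we conclude as in (i). \qed

\subsection{Proof of Proposition \ref{prop:response}}

Put $X:=\sigma_0(F-\E_\IIC F)$, so that $|X|\le1$. By \eqref{eq:detect}, the quantity to be bounded is $|\E[\Psi X]|$, and
\begin{equation}\label{eq:step0}
\big|\E[\Psi X]-\E[\Psi\,\E[X\mid\cF_R]]\big|
=\big|\E[(\Psi-\E[\Psi\mid\cF_R])X]\big|\le\mathbf I .
\end{equation}

\textbf{Linearization.} On $B(r)$, write $\phi=Z+H$, where $Z$ is independent of $\cF_R$. Let $X^\flat$ be the conditional expectation of $X$ given $\phi$ on $B(r)$, viewed as a function on $\mathbb R^{B(r)}$. Then
\[
\E[X\mid\cF_R]=\Gamma(H),\qquad\text{where}\quad\Gamma(a):=\E[X^\flat(Z+a)].
\]
Let $Q$ be the inverse of the covariance matrix of $Z$. The variance of the field at a lattice point, given its values at all other lattice points, is $1$. Hence $Q_{xx}\le1$, and so $|Q_{xz}|\le1$. Differentiating the Gaussian density gives
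\[
\partial_x\Gamma(a)=\E[X^\flat(Z+a)(QZ)_x],\qquad
\partial_x\partial_z\Gamma(a)=\E\big[X^\flat(Z+a)\big((QZ)_x(QZ)_z-Q_{xz}\big)\big].
\]
Therefore $|\partial_x\Gamma|\le1$ and $|\partial_x\partial_z\Gamma|\le2$. Set $\kappa_x:=\E[\partial_x\Gamma(H)]$ and $\gamma(a):=\Gamma(a)-\sum_x\kappa_xa_x$. Then
\begin{equation}\label{eq:grad}
|\partial_x\gamma(a)|\le2\sum\nolimits_{z\in B(r)}\big(|a_z|+\E|H_z|\big).
\end{equation}

\textbf{The linear part.} By the Cameron--Martin formula and Lemma \ref{lem:dynkin},
\[
\sum\nolimits_x\kappa_x=\tfrac{d}{dt}\E[X(\phi+t)]\big|_{t=0}=\E[XM_r]=0 .
\]
It follows that
\begin{equation}\label{eq:linear}
\E\Big[\Psi\sum\nolimits_x\kappa_xH_x\Big]=\sum\nolimits_x\kappa_x\big(\bar f(x)-\bar f(0)\big).
\end{equation}
This vanishes if $w$ is invariant. In general, \eqref{eq:harnack} bounds its absolute value by $C|B(r)|(r/R)\bar f(0)\le C|B(r)|^2\mathbf S$.

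\textbf{The remainder.} For a cluster $K$, let $H^K$ be the value of $H$ after the sign of $K$ is reversed. This reversal preserves the conditional law given $|\phi|$. Hence
\[
\E[\Psi\gamma(H)]=\tfrac12\,\E\sum\nolimits_K\sigma_Kw(K)\big(\gamma(H)-\gamma(H^K)\big).
\]
We have $|H_x-H_x^K|\le2\sum_y\mathbf p(x,y)|\phi_y|\one_{y\in K}$. Applying \eqref{eq:grad} along the segment from $H$ to $H^K$, we obtain
\[
|\E[\Psi\gamma(H)]|\le2\sum_{x,z\in B(r)}\sum_y\mathbf p(x,y)\,
\E\big[w(\cC_y)|\phi_y|\big(|H_z|+|H_z^{\cC_y}|+\E|H_z|\big)\big].
\]
Reversing the sign of $\cC_y$ once more shows that $|H_z^{\cC_y}|$ and $|H_z|$ contribute equally. By \eqref{eq:H}, the right-hand side is thus at most $C|B(r)|^2\mathbf S$. Together with \eqref{eq:step0} and \eqref{eq:linear}, this proves the proposition. \qed

\subsection{Proof of Proposition \ref{prop:influence}}

Write $Y=\widehat\Psi$. We claim that
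\begin{equation}\label{eq:poincare}
\E\big|Y-\E[Y\mid\cF_R]\big|\le C\,\E[YT_R].
\end{equation}
Let $O:=\{\chi_R>0\}$. For a finite set $S\subset O$, let $Y_S$ be the conditional expectation of $Y$ given the field on $S\cup O^c$. Raising the values on $S$ adds a non-negative function supported in $\tB(R+1)$ to the conditional mean of the field, and it does not change the conditional covariance. So $Y_S$ is a bounded non-decreasing function of $(\phi_v)_{v\in S}$.

As $S$ increases to a dense subset of $O$, we have $Y_S\to Y$ in $L^2$. It therefore suffices to prove \eqref{eq:poincare} for $Y_S$. After mollifying in the variables $(\phi_v)_{v\in S}$, we may assume that $Y_S$ is smooth in them, with bounded non-negative derivatives.

Given $\cF_R$, the vector $(\phi_v)_{v\in S\cap U(R)}$ is a constant plus a centered Gaussian vector $Z$ whose entries have variance at most $C$. Let $Z'$ be an independent copy of $Z$. Pisier's inequality \cite{Pisier}, obtained by differentiating along $Z\cos t+Z'\sin t$ for $0\le t\le\pi/2$, gives
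\[
\E\big|Y_S-\E[Y_S\mid\cF_R]\big|
\le\frac\pi2\,\E\Big|\sum_{v\in S\cap U(R)}Z'_v\,\partial_vY_S\Big|
\le C\sum_{v\in S}\chi_R(v)\,\E[\partial_vY_S].
\]
Since $\E[T_R\phi_v]=\chi_R(v)$, which vanishes off $O$, Gaussian integration by parts identifies the last sum with $\E[Y_ST_R]$. This proves \eqref{eq:poincare}.

By invariance, $\E[\Psi\phi_x]=f(x)$ takes the same value at all $x\in B(2R)$. Hence $\E[\Psi T_R]=0$, and
\[
\mathbf I\le2\,\E|\Psi-\widehat\Psi|+C\,\E[\widehat\Psi T_R]
=2\,\E|\Psi-\widehat\Psi|+C\,\E[(\widehat\Psi-\Psi)T_R].
\]
This proves the proposition. \qed

\subsection{Proof of Theorem \ref{thm:trans}}

In this subsection, constants depend on the graph. We let $B(R)$ be the graph ball around a fixed vertex $0$, let $\partial B(R)$ consist of its vertices that have a neighbor outside it, and replace $2d$ by the degree. Facts (F1) and (F2) remain valid. The coupling of \cite{Lupu} holds on all transient graphs, and the clusters are bounded on transitive ones by \cite{DPR22}. Lemma \ref{lem:dynkin} is unchanged. In the proof of Lemma \ref{lem:sign}, choose first $s$ and then $\rho$ large. Boundedness of clusters and transience show that the error term tends to $0$ as $\rho\to\infty$.

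Let $\delta_R:=\sup\{G(x,y):\mathrm{dist}(x,y)\ge R/2\}$. Then $\mathrm{Var}(H_x)\le\delta_R$ for $x\in B(R/2)$, and we replace $R^{-1/2}$ by $\delta_R^{1/2}$ in the definition of $\mathbf S$. For invariant weights, \eqref{eq:linear} vanishes, so \eqref{eq:harnack} is not needed. The proofs of both propositions, and of \eqref{eq:Ibound} and \eqref{eq:Sbound}, then apply word for word. With $R$ chosen as in Section \ref{sec:monoproof}, we obtain for fixed $\rho$, small $\nu(\cA)$ and all $\rho$-observables $F$,
\[
|\widehat\P_\cA[F]-\E_\IIC F|\le C\nu(\cA)^{1/2}+C|B(\rho)|^2\,\delta_R^{1/2}\log|B(2R)| .
\]
It remains to check that $\delta_R^{1/2}\log|B(2R)|\to0$ as $R\to\infty$. We use two standard facts \cite[Sections 5 and 14]{Woess}. First, a transient transitive graph either satisfies $|B(R)|\asymp R^D$ for an integer $D\ge3$, or grows faster than every polynomial. Second, $|B(R)|\ge cR^D$ implies that the $t$-step transition probabilities are at most $Ct^{-D/2}$. We sum these over $t\ge R/2$. In the case of polynomial growth, $\delta_R\le CR^{-1/2}$ and $\log|B(2R)|\le C\log R$. In the other case, $\delta_R\le CR^{-4}$ and $\log|B(2R)|\le CR$. \qed

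\section{Local statistics of large clusters}\label{sec:equi}

We prove Theorem \ref{thm:equi} by showing that a weak exponential tilt does not move the local law away from $\P_\IIC$. Fix $r$. For $\beta\in(0,1)$ and $n\ge1$, set
\[
\lambda:=\tfrac1{10}\beta n^{-2/d}.
\]
Let $V$ be a function of $|\phi|$ on $\tB(r)$ with values in $[\lambda,3\lambda]$, and let $V_x$ be its translates. We consider the invariant weight
\begin{equation}\label{eq:tilt}
w(K):=\one_{|K|\ge n}\exp\Big(-\sum\nolimits_{x\in K\cap\Z^d}V_x\Big),
\end{equation}
and put $m_+:=m+e^{-4\lambda n}$, where $m=\E[w(\cC_0)]$ as before.

\begin{proposition}\label{prop:tilt}
For every $r\ge1$ and $\epsilon\in(0,1)$, there exist $\beta$ and $n_0$ such that for all $n\ge n_0$, all $V$ as above and all $r$-observables $F$,
\[
\big|\E[(F-\E_\IIC F)\,w(\cC_0)]\big|\le\epsilon\,m_+ .
\]
\end{proposition}

\subsection{Proof of the upper bound assuming Proposition \ref{prop:tilt}}

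We may assume $\epsilon<1$. Apply the proposition with $\epsilon/10$, and write $\mu=\E_\IIC F$. For $t\in[0,\lambda]$, let $w_t$ be the weight \eqref{eq:tilt} with $V=2\lambda-t(F-\mu)$, and put
\[
Z(t):=\E\big[w_t(\cC_0)/|\cC_0|\big].
\]
By \eqref{eq:MT},
\[
Z'(t)=\E[w_t(\cC_0)(\overline F(\cC_0)-\mu)]=\E[w_t(\cC_0)(F-\mu)].
\]
Since $w_t(K)\le e^{-\lambda|K|}$, we have $\E[w_t(\cC_0)]\le5nZ(t)+e^{-5\lambda n}$. The proposition therefore gives
\[
Z'(t)\le\tfrac12\epsilon n\,Z(t)+e^{-4\lambda n}.
\]
As $Z(0)\le e^{-2\lambda n}$, Gr\"onwall's inequality yields $Z(\lambda)\le2e^{(\epsilon/2-2)\lambda n}$. On the event $\{|\cC_0|=n,\ \overline F(\cC_0)>\mu+\epsilon\}$, we have $w_\lambda(\cC_0)\ge e^{(\epsilon-2)\lambda n}$. So this event has probability at most
\[
2ne^{-\epsilon\lambda n/2}=2n\exp\big(-\tfrac1{20}\epsilon\beta n^{1-2/d}\big).
\]
Applying the same bound to $1-F$ and summing over the volume proves \eqref{eq:equi}. \qed

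\subsection{Second moments under the tilt}

The tilt is too strong for \eqref{eq:gauss} to be useful. We replace \eqref{eq:gauss} by a bound that holds for all connected sets at once. Let $\rho:=\lfloor\log^2n\rfloor$. For $x\in\Z^d$, let $H^{(x)}$ be the function that vanishes on $\overline{\cC_x}$, equals $\phi$ at all other points off $U(\rho)$, and is harmonic in $U(\rho)\setminus\overline{\cC_x}$.

\begin{lemma}\label{lem:moments}
Fix $R\ge2r$ and $\beta$. For all $n\ge n_0(R,\beta)$, all $V$ and all $x\in\Z^d$,
\begin{align}
\E[w(\cC_x)\,\phi_0^2]&\le Cm_+,\label{eq:ma}\\
\E[w(\cC_x)\,H_z^2]&\le C(R^{-1/2}+\beta)\,m_+,&&z\in B(r),\label{eq:mb}\\
\E[w(\cC_x)\,(H_z^{(x)})^2]&\le C\beta\,m_+,&&z\in B(\rho/2).\label{eq:mc}
\end{align}
\end{lemma}

\begin{proof}
Let $X$ be one of $\phi_0$, $H_z$ and $H_z^{(x)}$, and let $X_y$ be its translate by $y-x$. Let $a$ be $1$, $R^{-1/2}+\beta$ and $\beta$ respectively. By \eqref{eq:MT}, the left-hand side equals $\E[w(\cC_0)\Theta]$, where
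\[
\Theta:=|\cC_0|^{-1}\sum\nolimits_{y\in\cC_0\cap\Z^d}X_y^2 .
\]
By Jensen's inequality and \eqref{eq:MT}, $\E\Theta^2\le\E X^4\le C$. We will show that
\begin{equation}\label{eq:animal}
\P\big(n\le|\cC_0|\le5n,\ \Theta>Ca\big)\le2e^{-10\lambda n}.
\end{equation}
Since $w(\cC_0)\le e^{-5\lambda n}$ when $|\cC_0|>5n$, the Cauchy--Schwarz inequality then gives $\E[w(\cC_0)\Theta]\le Cam+Ce^{-5\lambda n}$. This proves the lemma for large $n$.

\textbf{A uniform bound.} Call $S\subset\Z^d$ an \emph{animal} if it is connected, contains $0$ and has at most $5n$ points. Let $q\ge2$ be an integer with $q^d\le n$, and let $k:=\lceil n/q^d\rceil$. A \emph{piece} is a subset of some animal that has at most $k$ points, all congruent modulo $q\Z^d$. Every animal is a union of at most $q^d+5n/k\le6q^d$ pieces.

To count the pieces, list the points of a piece in the order in which a depth-first tour of the animal visits them. The increments form a vector in $\Z^{dk}$ of $\ell^1$-norm at most $10n$. The number of pieces is therefore at most
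\[
2^{dk}\binom{10n+dk}{dk}\le e^{C_1k\log q},
\]
for a constant $C_1\ge2$.

Let $(Y_y)$ be a centered Gaussian family whose covariance matrix on each piece has operator norm at most $v$. On a piece, $\E\exp(\sum_yY_y^2/4v)\le2^{k/2}$. By Markov's inequality and a union bound, for every $t\ge C_1k\log q$,
\begin{equation}\label{eq:uniform}
\P\Big(\sum\nolimits_{y\in S}Y_y^2>60\,q^dvt\ \text{ for some animal }S\Big)\le e^{-t}.
\end{equation}

\textbf{Large scales.} Suppose that $\mathrm{Var}(Y_y)\le C/\rho$, and that $|\mathrm{Cov}(Y_y,Y_{y'})|\le C|y-y'|^{2-d}$ for $|y-y'|\ge C\rho$. Take $q=\lceil(n^{2/d}\rho)^{1/d}\rceil$. On a piece, the absolute row sums of the covariance matrix are at most
\[
C/\rho+Cq^{2-d}k^{2/d}\le C/\rho+Cn^{2/d}q^{-d}\le C/\rho .
\]
Moreover, $k\log q=o(n^{1-2/d})$. So we may use \eqref{eq:uniform} with $v=C/\rho$ and $t=10\lambda n=\beta n^{1-2/d}$. Outside an event of probability $e^{-10\lambda n}$, we obtain
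\begin{equation}\label{eq:large}
\sum\nolimits_{y\in S}Y_y^2\le C\beta n\quad\text{for all animals }S .
\end{equation}

Consider $X=H_z^{(x)}$. By (F2), given $\cC_0$, the family $(X_y)_{y\in\cC_0\cap\Z^d}$ is centered Gaussian. Each $X_y$ is a sub-probability average of the field off $\cC_0$ over the boundary of a box of radius $\rho$. The Green's function with killing on $\cC_0$ is at most $G$, so the variance and covariance bounds above hold. Applying \eqref{eq:large} conditionally, to subsets of $\cC_0$, proves \eqref{eq:animal} in this case.

\textbf{Small scales.} Next consider $X=H_z$. Let $R_j:=2^jR$, and choose $J$ with $\rho\le R_J<2\rho$. Write
\[
X=\sum_{0\le j<J}D_j+\E[\phi_z\mid\cF_{R_J}],\qquad
D_j:=\E[\phi_z\mid\cF_{R_j}]-\E[\phi_z\mid\cF_{R_{j+1}}].
\]
The translates of the last term satisfy \eqref{eq:large}. The variable $D_j$ has variance at most $C/R_j$, depends only on the field in $\tB(2R_j)$, and is independent of $\cF_{2R_j}$. Its translates by $5R_j\Z^d$ are therefore independent.

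Use \eqref{eq:uniform} with $q=5R_j$, $v=C/R_j$ and $t=C_1k\log q$. Outside an event of probability $\exp(-n/(10\rho)^d)$, the squares of the translates of $D_j$ sum to at most $CnR_j^{-1}\log(5R_j)$ over every animal. For large $n$, these $J$ exceptional probabilities add up to less than $e^{-10\lambda n}$. Minkowski's inequality now gives, outside an event of probability $2e^{-10\lambda n}$ and for every animal $S$,
\[
\Big(\frac1n\sum_{y\in S}X_y^2\Big)^{1/2}
\le C\sum_{j\ge0}\Big(\frac{\log(5R_j)}{R_j}\Big)^{1/2}+C\beta^{1/2}
\le C\big(R^{-1/4}+\beta^{1/2}\big).
\]
This proves \eqref{eq:animal} for $X=H_z$. For $X=\phi_0$, use the same argument with $z=0$ and $R=1$, replacing $\E[\phi_0\mid\cF_{R_0}]$ by $\phi_0$ in $D_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tilt}}

Fix integers $R\ge2r$ and $R'\ge4R$, and fix $\beta$. They will be chosen at the end, and $n$ is large in terms of all three. By the Cauchy--Schwarz inequality, \eqref{eq:ma} and \eqref{eq:mb},
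\begin{equation}\label{eq:Stilt}
\mathbf S\le C(R^{-1/2}+\beta)^{1/2}\,m_+ .
\end{equation}

\textbf{A monotone approximation.} Let $\cC^*$ be the set of lattice points whose clusters meet $B(2R)$. Let $\mathsf E^\pm$ be the events of Section \ref{sec:monoproof} for the property $|K|\ge n$. Define
\[
L:=3\lambda|B(3R)|+\sum\nolimits_{x\in\cC^*\setminus B(3R)}V_x,\qquad
\widehat\Psi:=e^{-L}(\one_{\mathsf E^+}-\one_{\mathsf E^-}).
\]
The variable $L$ depends only on the field off $U(2R)$. Hence $\widehat\Psi$ satisfies the hypothesis of Proposition \ref{prop:influence}. Also $e^{-L}\le w(K)$ for every cluster $K$ that meets $B(2R)$ and has $|K|\ge n$. In particular, $|\Psi-\widehat\Psi|\le2\sum_Kw(K)$, with the sum over clusters meeting $B(2R)$.

For $x\in B(2R)$, let $\mathsf X_x$ be the event that a cluster other than $\cC_x$ meets both $B(2R)$ and $\partial B(R')$. Suppose that $|\cC_x|\ge n$ and that $\mathsf X_x$ fails. All other clusters meeting $B(2R)$ then lie in $\tB(R')$, so their volume is less than $n$. Moreover, $e^{-L}\ge w(\cC_x)e^{-6\lambda|B(R')|}$. In all cases, therefore,
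\begin{equation}\label{eq:diff}
|\Psi-\widehat\Psi|\le\sum\nolimits_{x\in B(2R)}w(\cC_x)\big(6\lambda|B(R')|+2\cdot\one_{\mathsf X_x}\big).
\end{equation}

\textbf{A second crossing cluster is unlikely.} Let $\mathcal G$ be generated by $\cC_x$, the field on $\cC_x$, and $\cF_\rho$. Given $\mathcal G$, the field on $D:=U(\rho)\setminus\overline{\cC_x}$ is $\psi'+H^{(x)}$, where $\psi'$ is a GFF on $D$ with zero boundary values. The event $\mathsf X_x$ depends only on the field in $D\cap\tB(R')$. By (F2) and \eqref{eq:vol}, the corresponding event for $\psi'$ has probability at most $CR^d(R')^{-1/6}$.

On $D\cap\tB(R')$, the field agrees with $\psi'+u$, where $u:=\chi_{R'}H^{(x)}$ vanishes on $\partial D$. Harmonicity gives $\cE(H^{(x)},\chi_{R'}^2H^{(x)})=0$ on $D$. Hence
\[
\cE(u,u)=\tfrac12\int_D\big((\chi_{R'})'\big)^2(H^{(x)})^2\le C(R')\,\eta^2,
\qquad\eta:=\max_{z\in B(R'+1)}|H_z^{(x)}| .
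\]
It follows that
\[
\P(\mathsf X_x\mid\mathcal G)\le CR^d(R')^{-1/6}+C(R')\,\eta .
\]
Let $\widetilde w$ be obtained from $w(\cC_x)$ by omitting the terms $V_y$ with $y\in B(2\rho)$. It is $\mathcal G$-measurable. Since $\lambda\rho^d\to0$, we have $w(\cC_x)\le\widetilde w\le2w(\cC_x)$. Using \eqref{eq:mc}, we conclude that
\begin{equation}\label{eq:second}
\E[w(\cC_x)\one_{\mathsf X_x}]\le\zeta\,m_+,\qquad\zeta:=CR^d(R')^{-1/6}+C(R')\beta^{1/2}.
\end{equation}

\textbf{Choice of parameters.} By \eqref{eq:ma} and translation invariance,
\[
\E[w(\cC_x)(1+|T_R|)^2]\le C(R)\,m_+ .
\]
We combine this with \eqref{eq:diff}, \eqref{eq:second}, the Cauchy--Schwarz inequality and Proposition \ref{prop:influence} to get
\[
\mathbf I\le C(R)\big(\lambda|B(R')|+\zeta^{1/2}\big)m_+ .
\]
Now choose $R$ large, then $R'$ large, then $\beta$ small, and finally $n$ large. In view of \eqref{eq:Stilt}, this makes $\mathbf I+C|B(r)|^2\mathbf S\le\epsilon m_+$. Proposition \ref{prop:response} completes the proof. \qed

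\subsection{Proof of the lower bound and of Corollary \ref{cor:nonmono}}

Let $h$ be a large constant, and let $F:=\one_{|\phi_0|>h/2}$. We may assume that $\E_\IIC F<\frac12\,11^{-d}$. Let $N:=\lceil n^{1/d}\rceil$. Choose a function $u$, linear on edges, that equals $h$ on $B(2N)$, equals $-h$ on $B(5N)\setminus B(3N)$, vanishes off $B(6N)$, and satisfies $\cE(u,u)\le Ch^2N^{d-2}$.

We study $\phi+u$, using the coupling (F4). By \cite[Proposition 1]{RS}, with probability tending to $1$ as $N\to\infty$, any two lattice points of $B(N)$ visited by $\mathcal I$ are joined within $B(2N)$ by edges traversed by $\mathcal I$. For large $h$, Markov's inequality shows that the following holds with probability at least $3/4$: $\mathcal I$ visits $0$, and at least half of the points $x\in B(N)$ are visited by $\mathcal I$ and satisfy $\phi_x>-h/2$. On these two events, the cluster of $0$ for $\phi+u$ is positive and contains at least $N^d$ lattice points where $\phi+u>h/2$.

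If this cluster reaches $\partial B(5N)$, then a component of $\{\phi>h\}$ of volume at least $N$ meets $B(5N)$. By \eqref{eq:levelh}, this has probability at most $CN^d\exp(-ch^2N^{1/3})$. Consider the invariant property
\[
\cA_n:=\{K:\ |K|\ge n,\ \overline F(K)\ge11^{-d}\}.
\]
We have shown that, for large $n$, the cluster of $0$ for $\phi+u$ belongs to $\cA_n$ with probability at least $1/2$. By \eqref{eq:CM}, $\nu(\cA_n)\ge\exp(-Cn^{1-2/d})$. This completes the proof of Theorem \ref{thm:equi}.

For any invariant property $\cA$ and any observable $F'$, \eqref{eq:MT} gives $\widehat\P_\cA[F']=\widehat\P_\cA[\overline{F'}(\cC_0)]$. In the setting of Corollary \ref{cor:nonmono}, \eqref{eq:equi} therefore yields, for large $j$ and all $r$-observables $F'$,
\[
|\widehat\P_{\cA_j}[F']-\E_\IIC F'|\le\epsilon+\nu(\cA_j)^{-1}\exp\big(-c(r,\epsilon)n_j^{1-2/d}\big).
\]
Local convergence follows from Lemma \ref{lem:sign}. On the other hand, the properties $\cA_n$ constructed above satisfy $\widehat\P_{\cA_n}[F]\ge11^{-d}>2\,\E_\IIC F$. This proves the last assertion of the corollary. \qed

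\section{Existence and equivalence of the seven IICs}\label{sec:final}

\subsection{The probability of a given volume}

To apply Corollary \ref{cor:nonmono} to Type (6), we need a lower bound on $p_n:=\P(|\cC_0|=n)$ that is valid for every $n$.

\begin{lemma}\label{lem:exact}
For all $n\ge2$, we have $p_n\ge\exp(-C\log^3n)$.
\end{lemma}

\begin{proof}
Since every $p_n$ is positive, we may assume that $n$ is large. For an edge $e=\{x,y\}$, let $\zeta_e$ be the minimum of $\phi$ on $e$. Given the values of $\phi$ on $\Z^d$, these minima are independent, and
\begin{equation}\label{eq:bridge}
\P(\zeta_e>t\mid\phi|_{\Z^d})=1-e^{-(\phi_x-t)(\phi_y-t)/d},\qquad t\le\phi_x\wedge\phi_y .
\end{equation}

\textbf{Step 1: one likely volume at each scale.} Call $s$ \emph{good} if $p_s\ge(2s)^{-C_2}$. We claim that, for $C_2$ large, $(k/2,k]$ contains a good integer for every integer $k\ge1$. Enlarging $C_2$ makes any finitely many integers good, so we may assume that $k$ is large and that $1,2,3$ are good.

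The conditional density of $\zeta_e$ in \eqref{eq:bridge} is at most $C(1+|\phi_x-\phi_y|)$. Hence $\P(|\zeta_e-\zeta_{e'}|\le\epsilon)\le C\epsilon$ for $e\ne e'$. Take $\epsilon=k^{-8d-1}$. By \eqref{eq:vol}, the following hold together with probability at least $ck^{-1/2}$:
\begin{itemize}
\item $k\le|\cC^{>0}|\le k^4$;
\item $\phi\le k$ on $B(k^4)$;
\item the minima $\zeta_e$ of distinct edges of $\tB(k^4)$ differ by more than $\epsilon$.
\end{itemize}
On this event, consider the graph on $\cC^{>0}\cap\Z^d$ formed by the edges with $\zeta_e>j\epsilon$, and let $v_j$ be the number of vertices in its largest component. Then $v_0\ge k$, and $v_j=1$ once $j\epsilon\ge k$. At most one edge is lost at each step, so $v_{j+1}\ge v_j/2$. Thus $v_j\in(k/2,k]$ for some $j\le k/\epsilon+1$, and $v_j$ is then the volume of a component of $\{\phi>j\epsilon\}$.

A union bound over $j$, over the value of $v_j$ and over a point of $B(k^4)$ gives $h\ge0$ and $s\in(k/2,k]$ with $\P(|\cC^{>h}|=s)\ge k^{-C}$. By \eqref{eq:levelh}, $p_s\ge k^{-C}$, which proves the claim.

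\textbf{Step 2: a row of clusters.} We write $n+1=\sum_{i=1}^I(s_i+1)$, with every $s_i$ good and $I\le C\log n$, by a greedy procedure. If the remainder is $a\ge5$, choose a good $s\in((a-3)/2,a-3]$. The new remainder lies in $[2,3a/5]$. If the remainder is $a\in\{2,3,4\}$, choose $s=a-1$ and stop.

Let $\mathbf e$ be the first unit vector. Take a union bound over the positions of a leftmost and a rightmost lattice point of a cluster, and translate. This gives a vector $u_i\in\Z^d$ such that, with probability at least $n^{-C}$, the cluster $\cC_0$ has volume $s_i$, contains $u_i$, and has all its lattice points in $\{x:0\le x\cdot\mathbf e\le u_i\cdot\mathbf e\}$. Let $\mathsf D_i$ be the translate of this event by $a_i$, where
\[
a_1:=0,\qquad z_i:=a_i+u_i+\mathbf e,\qquad a_{i+1}:=z_i+\mathbf e .
\]
On $\mathsf D_1\cap\dots\cap\mathsf D_{i-1}$, the closure $D$ of $\cC_{a_1}\cup\dots\cup\cC_{a_{i-1}}$ lies in $\{x\cdot\mathbf e\le z_{i-1}\cdot\mathbf e\}$. In a loop soup for which $\mathsf D_i$ holds, $\cC_{a_i}$ avoids this half-space. Deleting the loops that meet $D$ therefore leaves $\cC_{a_i}$ unchanged. By (F2), the conditional probability of $\mathsf D_i$ given the earlier clusters is at least $\P(\mathsf D_i)$.

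Together with (F1), this shows that with probability at least $\pi_n:=\exp(-C\log^2n)$, all the $\mathsf D_i$ hold and $\phi$ is positive at all the $a_i$ and $z_i$. By a union bound, with probability at least $\pi_n/2$ we have in addition $\pi_n^2\le|\phi_x|\le C'\log n$ at every $z_i$ and each of its neighbors, for a large constant $C'$.

\textbf{Step 3: joining the clusters.} Call an edge open if $\phi$ does not vanish on it. Given $\phi|_{\Z^d}$, the edges are open independently. For each $i<I$, we open the two edges at $z_i$ parallel to $\mathbf e$ and close the other edges at $z_i$. By \eqref{eq:bridge} and the bounds on $\phi$, each of these at most $2dI$ prescribed states has conditional probability at least $\exp(-C\log^2n)$.

No $z_i$ belongs to any $\cC_{a_j}$. So after this modification, the lattice points of the cluster of $0$ are exactly those of $\cC_{a_1},\dots,\cC_{a_I}$, together with $z_1,\dots,z_{I-1}$. Their number is $\sum_is_i+I-1=n$. Hence $p_n\ge\frac12\pi_n\exp(-CI\log^2n)$, and the lemma follows.
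\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Types (1) and (3) follow from Theorem \ref{thm:mono}(ii), and Types (4) and (5) from Theorem \ref{thm:mono}(i). Type (6) follows from Corollary \ref{cor:nonmono} and Lemma \ref{lem:exact}. For the two remaining types, (F4) shows that the law of $\phi-h$ satisfies the hypothesis of Lemma \ref{lem:sign}. It is thus enough to prove convergence uniformly over $r$-observables $F$, for each $r$.

\textbf{Type (2).} Write the level as $-h$, with $h\downarrow0$. By (F4), the Cameron--Martin formula and Lemma \ref{lem:dynkin},
\begin{align*}
\E\big[F(|\phi+h|);\ \cC^{>-h}\text{ is unbounded}\big]
&=\E\big[F(|\phi+h|)\,\mathrm{sign}(\phi_0+h)\big]\\
&=\E\big[\sigma_0F\,e^{hM_r-h^2\mathrm{Var}(M_r)/2}\big]\\
&=h\kappa\,\E_\IIC F+O(h^2),
\end{align*}
where the implied constant depends only on $d$ and $r$. Dividing by the same identity for $F=1$ gives the result.

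\textbf{Type (7).} Apply (F4) to $-\phi$. Given the loop soup, and given that $\mathcal I$ avoids the loop cluster of $0$, the probability that $\mathcal I$ meets $\tB(r)$ is at most $C(r)h^2$. Put $g_h:=|\cC_0|e^{-h^2\capa(\cC_0)/2}$, which is bounded for each $h>0$. Then
\[
\left|\frac{\E\big[F(|\phi-h|)\,|\cC^{>h}|\big]}{\E|\cC^{>h}|}-\frac{\E[Fg_h]}{\E g_h}\right|\le C(r)h^2 .
\]
By \eqref{eq:MT} and Theorem \ref{thm:equi}, for every $\epsilon>0$,
\[
\big|\E[(F-\E_\IIC F)g_h]\big|
\le\epsilon\,\E g_h+\E\big[|\cC_0|;\ |\overline F(\cC_0)-\E_\IIC F|>\epsilon\big]
\le\epsilon\,\E g_h+C(r,\epsilon).
\]
Since $\E g_h\uparrow\E|\cC_0|=\infty$ as $h\downarrow0$, the result follows.

\textbf{One-endedness.} It suffices to consider the component of $0$ in $\{\xi>0\}$. It is the union of $\{\ell>0\}$ and the clusters of $\psi$ that meet this set, so it is unbounded. Given $N$, choose an integer time $t$ after which $W$ avoids $\tB(N)$. The set of points at which $W$ accumulates local time after $t$ is connected and unbounded. A point of the component is connected to this set outside $\tB(N)$, unless it lies in $\tB(N)\cup W[0,t]$ or in a cluster of $\psi$ meeting $\tB(N)\cup W[0,t]$. These exceptional points form a bounded set. Removing $\tB(N)$ therefore leaves exactly one unbounded component. \qed

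\begin{thebibliography}{99}

\bibitem{BS} D. Basu and A. Sapozhnikov. Kesten's incipient infinite cluster and quasi-multiplicativity of crossing probabilities. \emph{Electron. Commun. Probab.} 22, 2017.

\bibitem{CD} Z. Cai and J. Ding. Incipient infinite clusters and volume growth for Gaussian free fields and loop soups on metric graphs. arXiv:2412.05709.

\bibitem{CDhigh} Z. Cai and J. Ding. One-arm exponent of critical level-set for metric graph Gaussian free field in high dimensions. \emph{Probab. Theory Related Fields}, 2025.

\bibitem{CDone} Z. Cai and J. Ding. One-arm probabilities for metric graph Gaussian free fields below and at the critical dimension. Preprint, 2024.

\bibitem{CDscale} Z. Cai and J. Ding. Scaling limit of critical loop soup clusters in three, four, and five dimensions. arXiv:2609.08702.

\bibitem{CCHS} S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe. Robust construction of the incipient infinite cluster in high dimensional critical percolation. arXiv:2502.10882.

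\bibitem{CGGK} J. T. Cox, A. Gandolfi, P. S. Griffin and H. Kesten. Greedy lattice animals I: upper bounds. \emph{Ann. Appl. Probab.} 3, 1993.

\bibitem{DW} J. Ding and M. Wirth. Percolation for level-sets of Gaussian free fields on metric graphs. \emph{Ann. Probab.} 48, 2020.

\bibitem{DPR22} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez. Cluster capacity functionals and isomorphism theorems for Gaussian free fields. \emph{Probab. Theory Related Fields} 183, 2022.

\bibitem{DPR23} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez. Critical exponents for a percolation model on transient graphs. \emph{Invent. Math.} 232, 2023.

\bibitem{DPRone} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez. Critical one-arm probability for the metric Gaussian free field in low dimensions. \emph{Probab. Theory Related Fields} 195, 2026.

\bibitem{Gao} Y. Gao. Critical one-arm probabilities for metric-graph loop soups in dimensions $d\ge3$. arXiv:2611.06298.

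\bibitem{HS} T. Hara and G. Slade. The scaling limit of the incipient infinite cluster in high-dimensional percolation. II. Integrated super-Brownian excursion. \emph{J. Math. Phys.} 41, 2000.

\bibitem{HJ} R. van der Hofstad and A. A. J\'arai. The incipient infinite cluster for high-dimensional unoriented percolation. \emph{J. Stat. Phys.} 114, 2004.

\bibitem{Jarai} A. A. J\'arai. Incipient infinite percolation clusters in 2D. \emph{Ann. Probab.} 31, 2003.

\bibitem{Kesten} H. Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields} 73, 1986.

\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{Lupu} T. Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44, 2016.

\bibitem{Pisier} G. Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986.

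\bibitem{RS} B. R\'ath and A. Sapozhnikov. On the transience of random interlacements. \emph{Electron. Commun. Probab.} 16, 2011.

\bibitem{RSZ} P.-F. Rodriguez, J. Shi and W. Zhang. On the one-arm probability for the metric graph Gaussian free field in high dimensions. arXiv:2611.05357.

\bibitem{Szn} A.-S. Sznitman. Coupling and an application to level-set percolation of the Gaussian free field. \emph{Electron. J. Probab.} 21, 2016.

\bibitem{Werner} W. Werner. A switching identity for cable-graph loop soups and Gaussian free fields. arXiv:2502.06754.

\bibitem{Woess} W. Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
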